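# Sharp small cap decoupling for the moment curve in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to $\delta^{-\varepsilon}$, the $\ell^pL^p$ decoupling constant of the moment curve in $\mathbb R^n$ on balls of radius $\delta^{-r}$, for all $n\ge2$, $r\ge1$ and $p\ge2$. For $r=[\frac{n+1}2]$ this enlarges Oh's range of exponents, about $n^2/2$, to the optimal range, about $3n^2/4$. We also prove the small cap mean value conjecture of Demeter, Guth and Wang in every dimension.

## 1. Introduction

Let $\gamma(t)=(t,\dots,t^n)$ and $E_If(x)=\int_If(t)e^{ix\cdot\gamma(t)}dt$. Let $N=1/\delta$ be an integer, let $B$ be a ball of radius $N^r$ and centre $c_B$, and put $w_B(x)=(1+|x-c_B|/N^r)^{-100n}$. Following Oh, let $D_p(n,r,\delta)$ be the best constant in
$$\|E_{[0,1]}f\|_{L^p(w_B)}\le D_p(n,r,\delta)\Big(\sum_{|\Delta|=\delta}\|E_\Delta f\|_{L^p(w_B)}^p\Big)^{1/p}.$$
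The main question is for which $p\geq 2$ one has
$$D_p(n,r,\delta)\lesssim_\varepsilon\delta^{-(\frac12-\frac1p)-\varepsilon}.\tag{1.1}$$

### Previous results

The literature is quoted from memory.

- For $r=n$, Bourgain–Demeter–Guth [BDG] proved (1.1) in the sharp range $p\le n(n+1)$.
- For $(n,r)=(4,2)$, Bourgain [B] and Bourgain–Demeter [BD] proved it for $p\le12$.
- For $r=[\frac{n+1}2]$, Oh [O] proved it for $p\le2k(k+1)$ if $n=2k$, and for $p\le2(k+1)^2$ if $n=2k+1$.
- Demeter–Guth–Wang [DGW] settled $n=2$.
- Guth–Maldague [GM] proved sharp estimates for $n=3$, which give $p\le6+2r$ for $2\le r\le3$. Maldague–Oh [MO] treated further parameter ranges for $n=3$.

For $n\ge4$, I know of no improvement of Oh's range at his value of $r$.

### New results

Given numbers $d_1,\dots,d_n$, put $S=\sum_jd_j$ and
$$\kappa=\max\Big\{\frac p2-1,\ \max_{0\le\theta\le1}\Big[(p-1)(1-\theta)-\sum_{j=1}^n(d_j-j\theta)_+\Big]\Big\}.\tag{1.2}$$

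**Theorem 1.** Let $n\ge2$, let $r\ge1$ be real, let $2\le p<\infty$, and put $d_j=\min(j,r)$. Then
$$\delta^{-\kappa}\lesssim D_p(n,r,\delta)^p\lesssim_\varepsilon\delta^{-\kappa-\varepsilon}.$$

**Corollary 2.** If $r\ge n/2$, then (1.1) holds if and only if $p\le2\sum_{j=1}^n\min(j,r)$. For $r=[\frac{n+1}2]$, the exact range is
$$p\le k(3k+1)\quad(n=2k),\qquad p\le(k+1)(3k+2)\quad(n=2k+1).$$

| $n$ | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|
| Oh | 8 | 12 | 18 | 24 | 32 | 40 |
| Best previously known to me | 10 | 12 | 18 | 24 | 32 | 40 |
| **This paper (sharp)** | 10 | **14** | **24** | **30** | **44** | **52** |

We prove a more general, anisotropic statement. The *spectrum* of a function is the support of its Fourier transform. For $c\in\mathbb R^n$, put
$$\Theta_c(t)=\Big\{\sum_j\xi_j\gamma^{(j)}(t)/j!:\ |\xi_j|\le N^{-c_j}\Big\}.$$

**Theorem 3.** Fix $b_1\ge\dots\ge b_n\ge0$ with $b_1\ge1$, and put $d_j=\min(j,b_j)$. Fix $C_0\ge1$ and $2\le p<\infty$. Let the points $t_i\in[0,1]$ be $1/N$-separated, and let $f_i$ be Schwartz functions with spectra in $\gamma(t_i)+C_0\Theta_d(t_i)$. Then
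$$\Big\|\sum_if_i\Big\|_p^p\lesssim_\varepsilon N^{\kappa+\varepsilon}\sum_i\|f_i\|_p^p.$$

The next statement was conjectured in [DGW] (with $a_k=1$). It was known for $n=2$ [DGW] and $n=3$ [GM].

**Corollary 4.** If $n\ge2$, $0\le\beta\le n-1$, $p\ge2$ and $|a_k|\le1$, then
$$\int_{[0,1]^{n-1}\times[0,N^{-\beta}]}\Big|\sum_{k=1}^Na_ke^{2\pi i(k\alpha_1+\dots+k^n\alpha_n)}\Big|^pd\alpha\lesssim_\varepsilon N^\varepsilon\big(N^{\frac p2-\beta}+N^{p-\frac{n(n+1)}2}\big).$$

### Method and credits

A sequence of counterexamples produces a Lipschitz, submodular entropy function of all the side lengths of a box (Sections 3–4). The key point is that this function has linear tangents at almost every point of a certain two-parameter family of boxes (Section 5). At those points, $L^2$ orthogonality and an elementary bilinear incidence bound become differential inequalities. We integrate them along an adaptively chosen path (Sections 6–7). No earlier decoupling theorem is used.

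Several ideas come from elsewhere. Uniformization and Lipschitz branching functions are standard in projection theory, and multiparameter submodular versions appear in Cohen–Pohoata–Zakharov [CPZ]. The quantity in Section 6 is modelled on the square functions of the high–low and wave envelope methods [GMW, GWZ, GM]. Lemma 7 is analogous to the product structure of Einsiedler–Katok [EK]. The flow argument in Section 7 is in the spirit of DiPerna–Lions.

## 2. Geometry, and consequences of Theorem 3

Inequalities between vectors are coordinatewise, and $e_j$ are the standard basis vectors. Put
$$\pi_j(x,t)=x\cdot\gamma^{(j)}(t)/j!,\qquad P_c(t)=\{x:|\pi_j(x,t)|\le N^{c_j}\text{ for all }j\}.$$
The map $x\mapsto(\pi_j(x,t))_j$ has determinant one. Taylor's formula gives
$$\pi_j(x,t')=\sum_{i\ge j}\binom ij(t'-t)^{i-j}\pi_i(x,t).\tag{2.1}$$
Hence, if $c_{j+1}-c_j\le w$ for all $j$ and $|t-t'|\lesssim N^{-w}$, then
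$$P_c(t)\subset CP_c(t'),\qquad\Theta_c(t)\subset C\Theta_c(t').\tag{2.2}$$
The second inclusion follows from the first by duality.

On the triangle $\mathcal T=\{(a,v):0\le v\le a\le1\}$, define
$$c(a,v)_j=\min(a+(j-1)v,\ b_j),\qquad d(a)=c(a,a).$$
Then $c(a,v)_1=a$, $c(a,v)_{j+1}-c(a,v)_j\le v$, $c(a,v)\le d(a)$, and $d(1)=d$. By Taylor's formula and (2.2),
$$\gamma(t')+C_0\Theta_d(t')\subset\gamma(t)+C\Theta_{d(a)}(t)\quad\text{if }|t-t'|\le N^{-a}.\tag{2.3}$$

Fix a Schwartz function $\psi$ with compact spectrum and $|\psi|\ge1$ on $[-2\pi,2\pi]^n$.

**Proof of Theorem 1.** Take $b_j=r$. For $z\in N^r\mathbb Z^n$, apply Theorem 3 to the functions $\psi((x-z)/N^r)E_\Delta f(x)$. Multiply by $w_B(z)$ and sum over $z$. This gives the upper bound, because
$$\sum_zw_B(z)|\psi((x-z)/N^r)|^p\sim w_B(x).$$

For the lower bound, centre $B$ at $0$ and let $f$ approximate a sum of point masses. By dominated convergence,
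$$N^{-rn}\int_{[-N^r,N^r]^n}\Big|\sum_{0\le k<N}a_ke^{ix\cdot\gamma(k/N)}\Big|^pdx\lesssim D_p^p\sum_k|a_k|^p.$$
Random signs give $D_p^p\gtrsim N^{p/2-1}$.

Next take $a_k=1$ for $k<N^{1-\theta}$ and $a_k=0$ otherwise. The sum has modulus $\gtrsim N^{1-\theta}$ whenever $\operatorname{dist}(x_j,2\pi N^j\mathbb Z)\le N^{j\theta}/(10n)$ for all $j$. These points fill a proportion $\gtrsim\prod_jN^{-(d_j-j\theta)_+}$ of the cube. This gives the other term of (1.2). ∎

**Proof of Corollary 2.** For $\theta\ge\frac12$, the term $j=1$ shows that the bracket in (1.2) is at most $(p-2)(1-\theta)\le p/2-1$. On $[0,\frac12]$ the bracket is affine, because $d_j\ge j/2$. Therefore $\kappa=\max(p/2-1,\ p-1-S)$, which equals $p/2-1$ exactly when $p\le 2S$. ∎

**Proof of Corollary 4.** Take $b=(n,\dots,n,n-\beta)$, so that $S=\frac{n(n+1)}2-\beta$. By (2.2) with $w=0$, Theorem 3 applies to
$$f_k(x)=a_ke^{ix\cdot\gamma(k/N)}\psi(N^{-b_1}x_1,\dots,N^{-b_n}x_n).$$
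Suppose $p\ge2S$. Then $p-1\ge n^2-n+1\ge n(n+1)/2$, so the bracket in (1.2) is nonincreasing and $\kappa=p-1-S$. Substitute $x_j=2\pi N^j\alpha_j$ and use periodicity. The mean value of the integrand in Corollary 4 is then $O(N^{p-S+\varepsilon})$.

For $p<2S$, Hölder's inequality bounds the mean value by $O(N^{p/2+\varepsilon})$. Multiplying by the volume $N^{-\beta}$ finishes the proof. ∎

The rest of the paper proves Theorem 3.

## 3. From a counterexample to a finite set

Suppose Theorem 3 is false. It is trivial for bounded $N$. So for some $\varepsilon_0>0$, the ratio $\|\sum f_i\|_p^p/\sum\|f_i\|_p^p$ exceeds $N^{\kappa+3\varepsilon_0}$ for arbitrarily large $N$.

Fix an integer $L\geq 1$. In this section constants may depend on $L$, and $X\lessapprox Y$ means $X\le C_L(\log N)^{C_L}Y$.

Decrease $N$ by a factor at most $2^L$ so that $N=K^L$, with $K$ a power of two. Put $a_l=l/L$. The intervals of *level* $l$ are $[iK^{-l},(i+1)K^{-l})\subset[0,1)$, and they have length $N^{-a_l}$. We write $t_\tau$ for the left endpoint of $\tau$, and $\Delta$ for intervals of level $L$.

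Split the family into $O_L(1)$ subfamilies with at most one point assigned to each $\Delta$, and use (2.3). For arbitrarily large $N=K^L$, we obtain functions $f_\Delta$ with spectra in $\gamma(t_\Delta)+C\Theta_d(t_\Delta)$ such that $f=\sum f_\Delta$ satisfies
$$\|f\|_p^p\ge N^{\kappa+2\varepsilon_0}\sum_\Delta\|f_\Delta\|_p^p>0.\tag{3.1}$$
Put $f_\tau=\sum_{\Delta\subset\tau}f_\Delta$.

### Maximal functions

For $\tau$ of level $l$, define the *$\tau$-coordinates* of $x$ by
$$y_j=N^{-d(a_l)_j}\pi_j(x,t_\tau).$$
Write $y=(y_1,y')$ and $|x|_\tau=|y|$. In these coordinates, a *tile* is a half-open unit lattice cube. A *block* is a box of the lattice tiling by translates of $[0,K)\times[0,1)^{n-1}$, so it consists of $K$ tiles.

If $\tau'$ is a child of $\tau$, then (2.2), applied to $c=d(a_l)+e_1/L\le d(a_{l+1})$ with $w=a_l$, gives
$$|x|_{\tau'}\lesssim|y_1|/K+|y'|.\tag{3.2}$$

Let $\nu_l=(n+1)(L+1-l)$, and define Peetre's maximal functions
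$$\mathcal M_\tau F(x)=\sup_z\frac{|F(x+z)|}{(1+|z|_\tau)^{\nu_l}},\qquad f_\tau^*=\mathcal M_\tau f_\tau.$$
They satisfy
$$\mathcal M_\tau F(x+z)\le(1+|z|_\tau)^{\nu_l}\mathcal M_\tau F(x).\tag{3.3}$$
Thus $\mathcal M_\tau F$ is constant up to bounded factors on each tile of $\tau$. By (3.2), $f^*_{\tau'}$ is constant up to bounded factors on each block of $\tau$, and $\mathcal M_\tau f_{\tau'}\lesssim f_{\tau'}^*$.

Let $F$ be a sum of some of the $f_\Delta$ with $\Delta\subset\tau$. By (2.3), its spectrum in $\tau$-coordinates has bounded diameter. A Schwartz reproducing kernel and Hölder's inequality give, in those coordinates,
$$\mathcal M_\tau F(z)^s\lesssim\int|F(y)|^s(1+|y-z|)^{-s\nu_l}dy\qquad(s=2,p).\tag{3.4}$$
In particular, $\|f_\Delta^*\|_p\lesssim\|f_\Delta\|_p$.

We have $\|f\|_p^p\lesssim\sum_{x\in\mathbb Z^n}f^*_{[0,1)}(x)^p$. Partition $\mathbb R^n$ into cubes $B$ of side $N^n$. By (3.3), the values of $f^*_{[0,1)}$ on each cube lie in $\lessapprox1$ dyadic ranges. For each $\Delta$, the sets $B+P_d(t_\Delta)$ have bounded overlap.

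Hence, for large $N$, (3.1) gives a cube $B$, a number $\lambda>0$ and a nonempty set $U\subset B\cap\mathbb Z^n$ such that $f^*_{[0,1)}\ge\lambda$ on $U$ and
$$\lambda^p|U|\ge N^{\kappa+\varepsilon_0}\sum_\Delta\int_{B+P_d(t_\Delta)}(f_\Delta^*)^p.\tag{3.5}$$

### Selecting children

**Lemma 5.** Let $\tau$ have level $l<L$, with $f_\tau\not\equiv0$. To each $x$ one can assign a nonempty set $\mathcal C(x,\tau)$ of children of $\tau$, and powers of two $G=G(x,\tau)$ and $M=M(x,\tau)$, such that:

(a) $M/2<|\mathcal C(x,\tau)|\le M\le K$ and $1\le G\lesssim M$.

(b) $f_\tau^*(x)\lessapprox Gf_{\tau'}^*(x)$ for every $\tau'\in\mathcal C(x,\tau)$.

(c) In each block, the points with prescribed values $G,M$ occupy $\lessapprox KM/G^2$ tiles.

*Proof.* Work in $\tau$-coordinates, translated so that the block is $[0,K)\times[0,1)^{n-1}$. Put $u=\max_{\tau'}f_{\tau'}^*(0)>0$. For integers $0\le s\le\log_2K$, set
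$$u_s=2^{-s}u,\qquad\mathcal C_s=\{\tau':u_s/2<f_{\tau'}^*(0)\le u_s\},\qquad F_s=\sum_{\tau'\in\mathcal C_s}f_{\tau'}.$$
Discard the empty classes. The class $\mathcal C_0$ is not empty.

For $x$ in the block, let $G_s(x)$ be the least power of two that is at least $\max(1,\mathcal M_\tau F_s(x)/u_s)$. Then $G_s(x)\lesssim|\mathcal C_s|$. The children in no class contribute $O(u)$ to $f^*_\tau(x)$, so
$$f_\tau^*(x)\lesssim\sum_sG_s(x)u_s.$$
Choose $s$ giving the largest term. Take $\mathcal C(x,\tau)=\mathcal C_s$ and $G=G_s(x)$, and define $M$ by (a). This proves (a) and (b).

For (c), choose a weight
$$W(y)\sim(1+|y_1|/K+|y'|)^{2-2\nu_l}$$
with spectrum in $\{|\xi_1|\lesssim1/K\}$. To construct it, convolve $(1+|y|)^{2-2\nu_l}$ with $|\psi|^2$ and dilate the first variable.

The $y_1$-frequencies of $f_{\tau'}$ lie in $K^lt_{\tau'}+O(1/K)$. So each $f_{\tau'}$ is orthogonal in $L^2(W)$ to all but $O(1)$ of the others. By (3.4), (3.2) and $\nu_l-\nu_{l+1}=n+1$,
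$$\begin{aligned}\sum_{k=0}^{K-1}\mathcal M_\tau F_s(ke_1)^2&\lesssim\int|F_s|^2W\lesssim\sum_{\tau'\in\mathcal C_s}\int|f_{\tau'}|^2W\\&\lesssim|\mathcal C_s|u_s^2\int(1+|y_1|/K+|y'|)^{-2n}dy\lesssim K|\mathcal C_s|u_s^2.\end{aligned}$$
If $G_s(x)=G>1$, then $\mathcal M_\tau F_s\gtrsim Gu_s$ on the tile containing $x$. Thus each $s$ with $|\mathcal C_s|\le M$ accounts for $O(KM/G^2)$ tiles. If $G=1$, (c) is trivial. ∎

Choose $x\in U$ uniformly at random. Starting from $\tau_0=[0,1)$, choose $\tau_{l+1}$ uniformly from $\mathcal C(x,\tau_l)$. The sequence $(G(x,\tau_l),M(x,\tau_l))_{l<L}$ takes $\lessapprox1$ values. Fix a most likely value $(G_l,M_l)_{l<L}$, and let $\Omega_0$ be the set of outcomes $(x,t_{\tau_L})$ with this value.

Each such outcome has probability at most $|U|^{-1}\prod_l(2/M_l)$. Therefore
$$|U|\prod_lM_l\lessapprox|\Omega_0|\le N^{n^2+1}.\tag{3.6}$$

### Uniformization

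Call $(c,w)\in[0,n]^n\times[0,1]$ *admissible* if $c_{j+1}-c_j\le w$ for all $j<n$. The admissible pairs form a compact convex set $\mathcal A$. For $(c,w)\in\mathcal A$, define functions of $(x,t)\in\Omega_0$ by
$$T_w=N^{-w}\lfloor N^wt\rfloor,\qquad Y(c,w)=\Big(T_w,\ \big(\lfloor N^{-c_j}\pi_j(x,T_w)\rfloor\big)_{j\le n}\Big).$$

Fix a $1/L$-net of $\mathcal A$ in the $\ell^1$ metric, with $J=O_L(1)$ elements. We claim there is $\Omega\subset\Omega_0$ with $|\Omega_0|\lessapprox|\Omega|$ such that, for each net point, the nonempty fibres of $Y(c,w)$ in $\Omega$ have the same size up to factors $\lessapprox1$.

To see this, pigeonhole a subset of density $\eta\gtrapprox1$ on which the $i$th fibre in $\Omega_0$ has size in $[s_i,2s_i)$, for each $i\le J$. At most $|\Omega_0|/s_i$ fibres of the $i$th kind meet this subset. Repeatedly delete any fibre of the $i$th kind with fewer than $\eta s_i/(2J)$ remaining points. At most $\eta|\Omega_0|/2$ points are deleted, and what remains is $\Omega$.

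## 4. The limiting entropy function

Now let $L\to\infty$. For each $L$, choose $N$ so large that all the $L$-dependent losses above are at most $N^{1/L^2}$. Let $(X,T)$ be uniformly distributed on $\Omega$. Write $\mathbf H$ for Shannon entropy, and take all logarithms to base $N$.

Say that one random variable *controls* another if each value of the first leaves $O(1)$ possible values of the second, with a constant depending only on $n$. For admissible pairs, (2.2) gives:

- If $c\le c'$ and $w\ge w'$, then $Y(c,w)$ controls $Y(c',w')$.
- If $w\le w'$, then $(Y(c,w),T_{w'})$ and $Y(c,w')$ control each other.

Also, a value of $Y(c',w)$ leaves $O(N^{\sum_j(c_j'-c_j)_+})$ values of $Y(c,w)$. Passing through the larger of $w,w'$, we see that each of $Y(c,w)$ and $Y(c',w')$ determines the other up to
$$O\big(N^{|c-c'|_1+|w-w'|}\big)\tag{4.1}$$
possibilities.

By the Arzelà–Ascoli argument, along a subsequence we have uniform limits
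$$\mathbf H(Y(c,w))-\mathbf H(X)\to H(c,w),\qquad\sum_{l<aL}\log G_l\to g(a),\qquad\sum_{l<aL}\log M_l\to\mu(a).$$
All three limits are Lipschitz and vanish at the origin. By Lemma 5(a),
$$0\le g(a')-g(a)\le\mu(a')-\mu(a)\le a'-a\qquad(a\le a').\tag{4.2}$$
Uniformization and (4.1) show that, for every admissible pair, $Y=Y(c,w)$ satisfies
$$\#\{\text{values of }Y\}\le N^{\mathbf H(Y)+o(1)},\qquad\max_y\mathbb P(Y=y)\le N^{-\mathbf H(Y)+o(1)}.\tag{4.3}$$

The chain rule gives
$$\log|\Omega|=\mathbf H(X)+\sum_l\mathbf H(T_{a_{l+1}}\mid X,T_{a_l}).$$
The terms on the right are at most $\log|U|$ and $\log M_l$ respectively. So (3.6) forces
$$\mathbf H(X)=\log|U|+O(L^{-2}),\qquad\mathbf H(T_{a_{l+1}}\mid X,T_{a_l})=\log M_l+O(L^{-2}).\tag{4.4}$$

Each value of $Y(d,1)$ specifies an interval $\Delta$ and a tile of volume $N^S$ inside $B+P_d(t_\Delta)$. By Lemma 5(b), $f_\Delta^*\gtrapprox\lambda/\prod_lG_l$ on that tile. There are at least $N^{\mathbf H(Y(d,1))}$ such values. Thus (3.5) and (4.4) give
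$$\boxed{\,p\,g(1)-H(d,1)-S\ge\kappa+\varepsilon_0.\,}\tag{4.5}$$
We will contradict this using the following properties.

**Proposition 6.** The following hold whenever all arguments of $H$ are admissible.

**(H1)** If $c\le c'$, then $0\le H(c,w)-H(c',w)\le|c-c'|_1$.

**(H2)** $H(c\wedge c',w)+H(c\vee c',w)\le H(c,w)+H(c',w)$.

**(H3)** For $w\le w'$, the difference $H(c,w')-H(c,w)$ is nondecreasing in $c$. It lies between $\mu(w')-\mu(w)$ and $w'-w$.

**(H4)** If $c_1=a$, $c\le d(a)$ and $\rho>0$, then
$$H(c,a)-H(c+\rho e_1,a+\rho)\le\rho-2\big(g(a+\rho)-g(a)\big).$$

**(H5)** Suppose $c_{j+1}-c_j=v$ and $0<\eta<\rho$. Put $c'=c-\rho e_j$ and $c''=c'-\rho e_{j+1}$. If $H(c'',v+\eta)>H(c'',v)$, then
$$2H(c'',v+\rho)-H(c'',v)\le2H(c',v+\rho)-H(c,v)+\eta.$$

*Proof.* (H1) follows from the counting statements above.

If each of $W_1,W_2$ controls $W_0$, submodularity of entropy gives
$$\mathbf H(W_1,W_2)\le\mathbf H(W_1)+\mathbf H(W_2)-\mathbf H(W_0)+o(1).\tag{4.6}$$
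Apply this to $W_1=Y(c,w)$, $W_2=Y(c',w)$ and $W_0=Y(c\vee c',w)$. The pair $(W_1,W_2)$ determines $Y(c\wedge c',w)$, so (H2) follows.

The difference in (H3) is the limit of $\mathbf H(T_{w'}\mid Y(c,w))$. Increasing $c$ coarsens the conditioning, up to $o(1)$. This entropy is at most $w'-w+o(1)$. It is at least $\mathbf H(T_{w'}\mid X,T_w)$, which tends to $\mu(w')-\mu(w)$ by (4.4). This proves (H3).

*Proof of (H4).* Put $c^l=(a_l,c_2,\dots,c_n)$, and consider $l$ with $a\le a_l<a_{l+1}\le a+\rho$. A value of $Y(c^{l+1},a_l)$ fixes an interval $\tau$ of level $l$ and confines $X$ to $O(1)$ blocks of $\tau$. If the tile of $X$ is also known, then $Y(c^l,a_l)$ is determined. Lemma 5(c) gives
$$\mathbf H(Y(c^l,a_l))-\mathbf H(Y(c^{l+1},a_l))\le\tfrac1L+\log M_l-2\log G_l+O(L^{-2}).$$
By (4.4),
$$\mathbf H(Y(c^{l+1},a_{l+1}))-\mathbf H(Y(c^{l+1},a_l))\ge\log M_l-O(L^{-2}).$$
Subtract, sum over $l$, and pass to the limit.

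*Proof of (H5).* Let $(X^1,T^1)$ and $(X^2,T^2)$ be copies of $(X,T)$ that share the value of $Y''=Y(c'',v)$ and are conditionally independent given it. Let $W_i$ be the value of $Y(c',v+\rho)$ on the $i$th copy.

The pair $(Y'',W_i)$ controls $Y(c'',v+\rho)$ on that copy. So conditional independence gives
$$\mathbf H(Y'',W_1,W_2)\ge2\mathbf H(Y(c'',v+\rho))-\mathbf H(Y'')-o(1).\tag{4.7}$$
The values of $Y(c,v)$ on the two copies control each other, and $W_i$ controls the $i$th one. By (4.6),
$$\mathbf H(W_1,W_2)\le2\mathbf H(Y(c',v+\rho))-\mathbf H(Y(c,v))+o(1).\tag{4.8}$$
It remains to prove that $\mathbf H(Y''\mid W_1,W_2)\le\eta+o(1)$.

Given the first copy, the condition $|T^1-T^2|\le N^{-v-\eta}$ confines the second copy to $O(1)$ fibres of $Y(c'',v+\eta)$. Summing over the values of $Y''$ and using (4.3), we get
$$\mathbb P\big(|T^1-T^2|\le N^{-v-\eta}\big)\le N^{H(c'',v)-H(c'',v+\eta)+o(1)}=o(1).$$
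Since $\log|\Omega|=O(1)$, this event contributes $o(1)$ to the conditional entropy. Its indicator also has entropy $o(1)$.

Outside this event, fix $W_1,W_2$. They specify the points $t_i=T^i_{v+\rho}$, and
$$N^{-v-\eta}\lesssim|t_1-t_2|\lesssim N^{-v}.$$
By (2.2), $X^1-X^2\in CP_{c''}(t_2)\subset CP_{c'}(t_2)$. Hence the difference $z$ of any two possible values of $X^1$ lies in $CP_{c'}(t_1)\cap CP_{c'}(t_2)$.

Admissibility of $(c'',v)$ gives $c_i-(i-j)v\le c_j-\rho$ for $i\ge j+2$. So (2.1) yields
$$(j+1)|t_2-t_1|\,|\pi_{j+1}(z,t_1)|\lesssim N^{c_j-\rho}.$$
It follows that $|\pi_{j+1}(z,t_1)|\lesssim N^{c''_{j+1}+\eta}$. Thus $X^1$ lies in $O(N^\eta)$ translates of $P_{c''}(t_1)$, which leaves $O(N^\eta)$ values of $Y''$. Together with (4.7) and (4.8), this proves (H5). ∎

## 5. Linear tangents

For $(a,v)\in\mathcal T$, let
$$m(a,v)=\#\{j:a+(j-1)v<b_j\}.$$
Since $b$ is nonincreasing, the indices counted are $1,\dots,m$. If $a<1$, then $m\ge1$. In the interior of $\mathcal T$, define the Borel function
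$$\sigma(a,v)=\limsup_{i\to\infty}2^i\big[H(c(a,v),v+2^{-i})-H(c(a,v),v)\big].$$
By (H3), $0\le\sigma\le1$, the function $\sigma$ is nondecreasing in $a$, and $\sigma(a,v)\ge\mu'(v)$ whenever $\mu'(v)$ exists.

Regard $\mathbb R^m$ as the span of $e_1,\dots,e_m$, and put
$$\Gamma_m=\{(u,s)\in\mathbb R^m\times\mathbb R:\ u_{j+1}-u_j\le s\text{ for }j<m\}.$$

**Lemma 7.** For almost every $(a,v)\in\mathcal T$ the following holds, with $c=c(a,v)$, $m=m(a,v)$ and $\sigma=\sigma(a,v)$. There are $h_1,\dots,h_m\in[0,1]$ and a sequence $\rho\downarrow0$ along which
$$H(c+\rho u,v+\rho s)=H(c,v)+\rho\Big(\sigma s-\sum_{j\le m}h_ju_j\Big)+o(\rho)\tag{5.1}$$
for every $(u,s)\in\Gamma_m$. If $\sigma>0$, then $h_1\ge h_2\ge\dots\ge h_m$.

*Proof.* Remove the lines $a+(j-1)v=b_j$ from the interior of $\mathcal T$, and work in one of the remaining open regions $O$. There $m$ is constant and $\zeta(a,v)=(c(a,v),v)$ is affine. The partial derivatives of $\zeta$ correspond to the directions
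$$D_1=\sum_{i\le m}\partial_i,\qquad D_2=\sum_{i\le m}(i-1)\partial_i+\partial_s.$$
The admissibility constraints with $j\ge m$ are strict at $\zeta(a,v)$. So $\zeta(a,v)+\xi$ is admissible for small $\xi\in\Gamma_m$, locally uniformly in $(a,v)\in O$.

*Step 1: mixed differences are small.* Take $0\le\varphi\in C_c^\infty(O)$ and define, for small $\xi\in\Gamma_m$,
$$\bar H(\xi)=\iint H(\zeta(a,v)+\xi)\varphi(a,v)\,da\,dv.$$
Moving the derivative onto $\varphi$ shows that $D_1\bar H$ and $D_2\bar H$ are Lipschitz. In the interior of the domain, (H2) and (H3) give the distributional inequalities
$$\partial_i\partial_k\bar H\le0\quad(i\ne k),\qquad\partial_i\partial_s\bar H\ge0.$$

The sum $\sum_i\partial_i\partial_s\bar H=\partial_sD_1\bar H$ is bounded, and its terms are nonnegative. So each $\partial_i\partial_s\bar H$ is bounded. Consequently
$$\partial_k\big(D_2-\partial_s-(k-1)D_1\big)\bar H=\sum_i(i-k)\partial_i\partial_k\bar H$$
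is bounded for every $k\le m$. Multiplying by $k$ and summing over $k$, we find that
$$-\sum_{i<k}(k-i)^2\partial_i\partial_k\bar H$$
is bounded. Its terms are again nonnegative. Hence every mixed second derivative of $\bar H$ is bounded.

Let $Q$ be a two-dimensional rectangle in the interior of $\Gamma_m$, with rational vertices and sides parallel to coordinate axes. Let $\square_\rho(a,v)$ be the alternating sum of $H$ over the four vertices of $\zeta(a,v)+\rho Q$. By (H2) or (H3), its sign does not depend on $(a,v)$. The bound on $\bar H$ therefore gives
$$\iint|\square_\rho|\,\varphi=O(\rho^2).$$
Divide by $\rho$ and sum over small dyadic $\rho$. It follows that $\square_\rho/\rho\to0$ along dyadic $\rho$, almost everywhere on $\{\varphi>0\}$. Using countably many $\varphi$, we get this for almost every $(a,v)\in O$ and all such $Q$ simultaneously.

*Step 2: tangents are linear.* Fix such a point at which $H\circ\zeta$ is also differentiable. By Rademacher's theorem this excludes only a null set. Choose dyadic $\rho\to0$ realizing the limsup that defines $\sigma$. Along a subsequence,
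$$\rho^{-1}\big[H(\zeta(a,v)+\rho\xi)-H(\zeta(a,v))\big]$$
converges locally uniformly on $\Gamma_m$ to a Lipschitz function $\Lambda(\xi)$.

By Step 1, all mixed derivatives of $\Lambda$ vanish in the interior of $\Gamma_m$. This interior is convex and projects onto each coordinate axis. So each first derivative of $\Lambda$ depends only on its own variable, and
$$\Lambda(u,s)=\Lambda_0(s)+\sum_{j\le m}\Lambda_j(u_j)$$
with Lipschitz functions $\Lambda_j$ on $\mathbb R$. By continuity this holds on all of $\Gamma_m$.

Differentiability of $H\circ\zeta$ says that
$$\Lambda_0(y)+\sum_{j\le m}\Lambda_j(x+(j-1)y)$$
is linear in $(x,y)$. The $m+1$ linear forms appearing here are pairwise nonproportional. Apply directional derivatives that annihilate all the summands but one. This shows that some higher distributional derivative of the remaining $\Lambda_j$ vanishes. Each $\Lambda_j$ is therefore a polynomial, and being Lipschitz it is affine.

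This proves (5.1). The coefficient of $s$ is $\Lambda(0,1)=\sigma$, and (H1) gives $0\le h_j\le1$.

*Step 3: monotonicity.* Suppose $\sigma>0$, and let $j<m$ and $0<\eta<1$. Put
$$u=-\sum_{j+2\le i\le m}e_i,\qquad u'=u-e_j,\qquad u''=u'-e_{j+1}.$$
The points $(u,0)$, $(u',1)$ and $(u'',s)$ with $s\geq 0$ lie in $\Gamma_m$. By (5.1),
$$H(c+\rho u'',v+\eta\rho)-H(c+\rho u'',v)=\sigma\eta\rho+o(\rho)>0$$
for small $\rho$ in our sequence. So (H5) applies with $c+\rho u$ in place of $c$ and $\eta\rho$ in place of $\eta$. Inserting (5.1) gives
$$h_j+h_{j+1}+2\sigma\le2h_j+2\sigma+\eta.$$
Let $\eta\to0$. ∎

## 6. Differential inequalities

Put $q=p/2$ and $V(a,v)=\sum_jc(a,v)_j$. With $c=c(a,v)$, define Lipschitz functions on $\mathcal T$ by
$$A=H(c,a)-H(c,v)-2g(a),\qquad R=H(c,v)+V,\qquad\Psi=-qA-R.$$
As motivation only, $-\Psi$ models the normalized exponent of
$$\sum_{|\tau|=N^{-v}}\int\Big(\sum_{\tau'\subset\tau,\ |\tau'|=N^{-a}}|f_{\tau'}|^2\Big)^q.$$
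We have $\Psi(0,0)=0$, and (4.5) says that
$$\Psi(1,1)\ge\kappa+\varepsilon_0.\tag{6.1}$$

Let $Z\subset[0,1]$ be the set where $\mu'$ is zero or undefined. Let $\chi$ be the indicator of $\{\sigma>0\}$. Then $\chi$ is nondecreasing in $a$, and $\chi=1$ when $v\notin Z$. Below, subscripts $a$ and $v$ denote partial derivatives.

**Lemma 8.** Almost everywhere in $\mathcal T$:

(i) If $a\in Z$, then $\Psi_a\le0$.

(ii) If $\chi=0$, then $\Psi_v\le0$.

(iii) If $\chi=1$, there is $\phi\in[0,1]$ with
$$\Psi_a\le(q-m)\phi,\qquad\Psi_v\le q-1-\binom m2\phi.$$

*Proof.* Work at a point where Lemma 7 holds, $A$, $R$ and $V$ are differentiable, and $\mu'(a)$ exists. By (5.1),
$$R_a=\sum_{j\le m}(1-h_j),\qquad R_v=\sigma+\sum_{j\le m}(j-1)(1-h_j).$$

Since $c(a+\rho,v)\ge c+\rho e_1$, properties (H3) and (H4) give
$$\begin{aligned}A(a+\rho,v)&\ge H(c+\rho e_1,a+\rho)-H(c+\rho e_1,v)-2g(a+\rho)\\&\ge A(a,v)-\rho+H(c,v)-H(c+\rho e_1,v).\end{aligned}$$
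Thus $-A_a\le1-h_1$.

Using instead $c(a+\rho,v)\ge c$, together with (H3) and (4.2), we get
$$\begin{aligned}A(a+\rho,v)-A(a,v)&\ge H(c,a+\rho)-H(c,a)-2\big(g(a+\rho)-g(a)\big)\\&\ge-\big(\mu(a+\rho)-\mu(a)\big).\end{aligned}$$
Thus $-A_a\le\mu'(a)$.

Finally, $c(a,v+\rho)\ge c$ and (H3) give
$$A(a,v+\rho)-A(a,v)\ge H(c,v)-H(c,v+\rho).$$
Thus $-A_v\le\sigma$.

Set $\phi=\max(0,-A_a)$, so that $\phi\le\min(1-h_1,\mu'(a))$. We have shown that
$$\Psi_a\le q\phi-\sum_{j\le m}(1-h_j),\qquad\Psi_v\le(q-1)\sigma-\sum_{j\le m}(j-1)(1-h_j).$$
These give (i) and (ii). If $\sigma>0$, Lemma 7 gives $1-h_j\ge1-h_1\ge\phi$ for every $j\le m$, which proves (iii). ∎

## 7. Integrating the inequalities

We show that $\Psi(1,1)\le\kappa$, contradicting (6.1).

We use the following standard fact. An almost-everywhere bound on a directional derivative of a Lipschitz function in a convex body can be integrated along every segment in that direction. This follows from Fubini's theorem and continuity.

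### The comparison function

Define
$$\Phi(a,v)=q(1-a)+(q-1)(1-v)+V(a,v)-S.$$
Where $m$ is constant,
$$\Phi_a=m-q,\qquad\Phi_v=\binom m2-q+1.\tag{7.1}$$
Also $\Phi(1,1)=0$, and $\Phi(\theta,\theta)$ is the bracket in (1.2).

Along the path $(a-s,v+s)$, the affine part of $\Phi$ increases at rate one. The first term of $V$ decreases at rate one, and no other term decreases. Moving to the diagonal in this way shows that
$$\Phi\le\kappa\quad\text{on }\mathcal T.\tag{7.2}$$

Each term of $V$ is a concave function of $a+(j-1)v$. So, for $(a',v')\le(a,v)$ and $x,y\ge0$,
$$\Phi(a'+x,v'+y)-\Phi(a',v')\ge\Phi(a+x,v+y)-\Phi(a,v).\tag{7.3}$$

We also need a bound along the diagonal:
$$\Psi(1,1)\le\Psi(t,t)+\Phi(t,t)\qquad\text{if }t<1\text{ and }q\ge\binom{m(t,t)+1}2.\tag{7.4}$$
To prove it, note that $q\ge\binom{m+1}2$ throughout $t\le v\le a\le1$. At almost every such point with $v\notin Z$ or $a\in Z$, Lemma 8 gives
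$$\Psi_a+\Psi_v\le2q-1-\binom{m+1}2=-(\Phi_a+\Phi_v).$$
Integrate along $a=v+h$ for generic small $h>0$. The exceptional set $\{v\le 1-h:v\in Z,\ v+h\notin Z\}$ has measure tending to zero with $h$. Since $\Psi+\Phi$ is Lipschitz, (7.4) follows.

### Simplifying the set $Z$

Fix $0<\varepsilon<1$, and put
$$k_m=\binom m2\Big/(q-m)\quad\text{if }m<q,\qquad k_m=n^2/\varepsilon\quad\text{if }m\ge q.$$
Lemma 8 gives, almost everywhere,
$$\Psi_a\le0\ \text{ for }a\in Z,\qquad\Psi_v\le q-1,\qquad\Psi_v+k_m\chi\Psi_a\le(q-1)\chi.\tag{7.5}$$

Let $C_1=(1+\max_m k_m)(1+\operatorname{Lip}\Psi)$. Choose a finite union $\tilde Z\subset[0,1)$ of intervals of the form $[s,t)$ whose symmetric difference $D$ with $Z$ has measure at most $\varepsilon/C_1$. Put
$$\tilde\Psi=\Psi-C_1|D\cap[0,a]|-C_1|D\cap[0,v]|,\qquad\tilde\chi=\max(\chi,1_{v\notin\tilde Z}).$$
Then $|\tilde\Psi-\Psi|\le2\varepsilon$. The function $\tilde\chi$ is nondecreasing in $a$ and equals one when $v\notin\tilde Z$.

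The inequalities (7.5) also hold for $(\tilde\Psi,\tilde Z,\tilde\chi)$. Indeed, both partial derivatives have only decreased. The new cases have $a\in D$ in the first inequality or $v\in D$ in the third, and there the subtracted constant $C_1$ suffices.

### One step of the path

Fix $(a,v)\in\mathcal T$ with $a<1$, and write $m=m(a,v)$ and $k=k_m$. Take a small square $Q$ with lower left corner $(a,v)$. On $Q\cap\mathcal T$, the value of $m$ is constant, and so is the membership of each coordinate in $\tilde Z$.

**Lemma 9.** Suppose $a\notin\tilde Z$, and that $v<a$ or $k\ge1$. For all sufficiently small $\rho>0$, there is $s\in[0,\rho]$ such that $(a+ks,v+\rho)\in\mathcal T$ and
$$\tilde\Psi(a+ks,v+\rho)\le\tilde\Psi(a,v)+(q-1)s.\tag{7.6}$$
If $v\notin\tilde Z$, we may take $s=\rho$.

*Proof.* If $v\notin\tilde Z$, then $\tilde\chi=1$ in $Q\cap\mathcal T$. Integrate the last inequality of (7.5) in the direction $(k,1)$.

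Otherwise $v<a$, so we may assume $Q\subset\mathcal T$. Mollify $\tilde\chi$ by averaging over small translations upward and to the right. This gives smooth functions $\chi_\eta$ on the lower left quarter $Q'$ of $Q$. They take values in $[0,1]$, are nondecreasing in the first variable, and converge to $\tilde\chi$ in $L^1(Q')$.

For $x\in[a,a+h]$, solve
$$\alpha_x'(t)=k\chi_\eta(\alpha_x(t),t),\qquad\alpha_x(v)=x,\qquad v\le t\le v+\rho.$$
If $h$ and $\rho$ are small, independently of $\eta$, these curves stay in $Q'$. Put
$$s(x)=\int_v^{v+\rho}\chi_\eta(\alpha_x(t),t)\,dt\in[0,\rho],$$
so that $\alpha_x(v+\rho)=x+ks(x)$.

Monotonicity of $\chi_\eta$ gives $\partial_x\alpha_x(t)\ge1$. So $(x,t)\mapsto(\alpha_x(t),t)$ is a diffeomorphism onto its image, with Jacobian at least one. The chain rule and (7.5) yield
$$\int_a^{a+h}\Big[\tilde\Psi(x+ks(x),v+\rho)-\tilde\Psi(x,v)-(q-1)s(x)\Big]dx\le\big(k\operatorname{Lip}\tilde\Psi+q\big)\|\chi_\eta-\tilde\chi\|_{L^1(Q')}.$$
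Let $\eta\to0$. By compactness, (7.6) holds for some $s\in[0,\rho]$ with some $x\in[a,a+h]$ in place of $a$. Now let $h\to0$. ∎

### Conclusion

Let $z(t)=|\tilde Z\cap[0,t]|$. Consider the quadruples $(a,v,a',v')$ satisfying
$$(a,v)\in\mathcal T,\qquad0\le v'\le z(v),\qquad z(a)\le a'\le a,$$
$$\tilde\Psi(a,v)\le(q-1)v,\qquad\tilde\Psi(a,v)\le\Phi(a',v')-\Phi(a,v)+\varepsilon a.\tag{7.7}$$
These conditions imply $(a',v')\in\mathcal T$ and $(a',v')\le(a,v)$. The quadruples form a compact set containing the origin. Choose one maximizing $a+v$, and write $m=m(a,v)$ and, if $a<1$, $k=k_m$.

**Case 1: $a<1$ and $a\in\tilde Z$.** By (7.5) and (7.3), the quadruple $(a+\rho,v,a'+\rho,v')$ satisfies all the conditions for small $\rho>0$. This contradicts maximality.

**Case 2: $a<1$, $a\notin\tilde Z$, and either $v<a$ or $k\ge1$.** Take $\rho,s$ from Lemma 9, with $s=\rho$ if $v\notin\tilde Z$. Put $x=0$ if $m<q$, and $x=ks$ if $m\ge q$. Consider
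$$(a+ks,\ v+\rho,\ a'+x,\ v'+\rho-s).$$
The conditions involving $z$ persist, since $z(a+ks)=z(a)$ and $z(v+\rho)\ge z(v)+\rho-s$. The first inequality in (7.7) persists by (7.6).

By (7.3) and (7.1), the right side of the second inequality increases by at least
$$(q-m)(ks-x)+\Big(q-1-\binom m2\Big)s+\varepsilon ks.$$
By the definition of $k_m$, this is at least $(q-1)s$. So the second inequality also persists, again contradicting maximality.

**Case 3: $a=1$.** By (7.5) and (7.7),
$$\tilde\Psi(1,1)\le\tilde\Psi(1,v)+(q-1)(1-v)\le q-1\le\kappa.$$

**Case 4: $v=a<1$ and $k<1$.** Then $m<q$ and $\binom m2<q-m$, so (7.4) applies. By (7.7) and (7.2),
$$\Psi(1,1)\le\tilde\Psi(a,a)+\Phi(a,a)+2\varepsilon\le\Phi(a',v')+3\varepsilon\le\kappa+3\varepsilon.$$

These cases are exhaustive, so $\Psi(1,1)\le\kappa+3\varepsilon$. Taking $\varepsilon<\varepsilon_0/3$ contradicts (6.1). This proves Theorem 3, and with it Theorem 1 and Corollaries 2 and 4. ∎

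## References

- [B] J. Bourgain, *Decoupling, exponential sums and the Riemann zeta function*, J. Amer. Math. Soc. (2017).
- [BD] J. Bourgain, C. Demeter, *Decouplings for surfaces in $\mathbb R^4$*, J. Funct. Anal. (2016).
- [BDG] J. Bourgain, C. Demeter, L. Guth, *Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three*, Ann. of Math. (2016).
- [CPZ] A. Cohen, C. Pohoata, D. Zakharov, *Lower bounds for incidences*, Invent. Math. (2025).
- [DGW] C. Demeter, L. Guth, H. Wang, *Small cap decouplings*, Geom. Funct. Anal. (2020).
- [EK] M. Einsiedler, A. Katok, *Invariant measures on $G/\Gamma$ for split simple Lie groups*, Comm. Pure Appl. Math. (2003).
- [GM] L. Guth, D. Maldague, *Small cap decoupling for the moment curve in $\mathbb R^3$*, Anal. PDE (2024).
- [GMW] L. Guth, D. Maldague, H. Wang, *Improved decoupling for the parabola*, J. Eur. Math. Soc. (2024).
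- [GWZ] L. Guth, H. Wang, R. Zhang, *A sharp square function estimate for the cone in $\mathbb R^3$*, Ann. of Math. (2020).
- [MO] D. Maldague, C. Oh, *On the small cap decoupling for the moment curve in $\mathbb R^3$*, arXiv (2024).
- [O] C. Oh, *Small cap decoupling inequalities: Bilinear methods*, arXiv (2019).
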